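\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\T}{\mathbb T}
\newcommand{\cl}{\mathcal C}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\begin{document}
\title{A rigorous bound on the high-temperature specific heat exponent of the 3-d Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
We prove that, as $T\downarrow T_c$, the internal energy of the spin-$\frac12$ Ising model on the simple cubic lattice lies within $(T-T_c)^{5/7-o(1)}$ of its critical value. This gives $\alpha\le 2/7$. We also prove that $\alpha\le\gamma/4$.
\end{abstract}

In 1994 Guttmann and Enting \cite{ge} carried the high-temperature series for the simple cubic Ising model to order $v^{26}$, where $v=\tanh\beta$ and $\beta=J/kT$, and estimated $\alpha=0.101\pm0.004$. To fix notation, let $\varepsilon(\beta)$ be the nearest-neighbour spin correlation and $\chi(\beta)$ the susceptibility. The specific heat is, up to a smooth positive factor, $C(\beta)=d\varepsilon/d\beta$. The exponents are defined by
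\[
C(\beta)=t^{-\alpha+o(1)},\qquad \chi(\beta)=t^{-\gamma+o(1)},\qquad t=\beta_c-\beta\downarrow0 .
\]
The series has since reached order $v^{50}$ \cite{af}, and the conformal bootstrap \cite{ch} gives $\alpha\approx0.110087$. The first of these methods rests on extrapolation, the second on unproved properties of the scaling limit.

Much less has been proved. Sokal \cite{so} showed that $\alpha\le\gamma/2$, and with $\gamma\le2$ \cite{ag} this gives $\alpha\le1$. Pei \cite{pei} recently showed that the effect of a boundary on the critical energy decays as a small power of the distance. Li, Mei and Xia \cite{lmx} then obtained the estimate on which we build. Let $\pi(R)$ be the magnetisation at $\beta_c$ at the centre of the box $\Lambda_R=[-R,R]^3$, with all spins outside the box fixed to $+1$. Their Theorem 1.1 gives $\liminf_{R\to\infty}[-\log\pi(R)/\log R]\ge1/2$. Thus
\begin{equation}\label{arm}
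\pi(R)\le A_0(1+R)^{-\rho}\qquad(R\ge0)
\end{equation}
holds for every $\rho<1/2$, with $A_0$ depending on $\rho$. Combining (\ref{arm}) with the inequalities of Lebowitz \cite{leb} and of Griffiths, Hurst and Sherman (GHS) \cite{ghs} leads to $\alpha\le1/2$. We know of no better bound in the literature.

Our result is as follows. {\em Suppose that (\ref{arm}) holds for some $0<\rho<3/4$. Then there is a constant $c$ such that, for $\beta_c/2<\beta<\beta_c$,}
\begin{equation}\label{main}
0\le\varepsilon(\beta_c)-\varepsilon(\beta)\le c\,t^{(3+4\rho)/(9-4\rho)}
\end{equation}
{\em and}
\begin{equation}\label{point}
C(\beta)\le c\,\chi(\beta)^s,\qquad s=\frac{3-4\rho}{6-4\rho}.
\end{equation}
As $\rho\uparrow1/2$ the two powers tend to $5/7$ and $1/4$. Neither inequality presupposes that any exponent exists. When the exponents do exist, the left side of (\ref{main}) is at least $t^{1-\alpha+o(1)}$, and we obtain
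\[
\alpha\le2/7\qquad\mbox{and}\qquad\alpha\le\gamma/4 .
\]

The method is to control the approach to $\beta_c$ with a small magnetic field. We bound the response of the energy to the field, and the specific heat in the field. Both bounds come from one inequality for random currents, (\ref{key}) below. Apart from (\ref{arm}) we use only classical tools: Griffiths' inequalities \cite{gr}, the GHS inequality and the switching lemma \cite{ghs,ai}.

\bigskip
We work on the torus $\T=(\mathbb Z/N\mathbb Z)^3$, with the maximum norm, and take $\beta_c/2\le\beta\le\beta_c$ and a field $0<h\le1$. Until we let $N\to\infty$, the symbols $\varepsilon$, $m$ and $\chi=\partial m/\partial h$ denote the nearest-neighbour correlation, magnetisation and susceptibility of this system. By GHS, $\chi\le m/h$. The sign $\lesssim$ denotes an inequality up to a factor depending only on $A_0$ and $\rho$.

The field is represented by a ghost vertex $g$, joined to every site by an edge of coupling $h$, so that $m=\langle\sigma_x\sigma_g\rangle$. Lattice edges are called bonds, and $\sum_{(u,w)}$ runs over the ordered pairs of sites that form a bond. Two kinds of graph will occur. One is the torus with its ghost. The other is the subgraph induced by a set $D$ of sites, with no ghost. In both, the couplings $J_e$ at a site add up to at most $\kappa=6\beta_c+1$.

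Let $E$ be the edge set of such a graph. For $F\subset E$, let $G_F(x,y)$ be the two-point function of the model with edge set $F$. Let $Z_F$ be its partition function, normalised so that $Z_\emptyset=1$. If $F'\subset F$, then
\begin{equation}\label{ratio}
1\le \frac{Z_F}{Z_{F'}}=\Big\langle\exp\sum_{xy\in F\setminus F'}J_{xy}\sigma_x\sigma_y\Big\rangle_{F'}\le\exp\sum_{e\in F\setminus F'}J_e .
\end{equation}
By Griffiths' inequalities this ratio increases with the couplings in $F'$. For a set $A$ of vertices, $F\setminus A$ denotes the edges of $F$ with no endpoint in $A$. We put $G_{F\setminus A}(x,y)=0$ if $x$ or $y$ lies in $A$.

A current $n$ assigns a non-negative integer to each edge, and has weight $J^n/n!=\prod_eJ_e^{n_e}/n_e!$. Its source set $\partial n$ consists of the vertices at which the incident $n_e$ have odd sum. We abbreviate $\{x\}\triangle\{y\}$ to $xy$, and similarly for four vertices. The currents on $F$ with no sources have total weight $Z_F$, and those with sources $xy$ have total weight $Z_FG_F(x,y)$.

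For a pair of currents, $x\lr y$ means that $x$ and $y$ are joined by edges on which $n_1+n_2>0$. The cluster of $x$ is written $\cl(x)$. For a function or event $\Phi$, put
\[
M_B[\Phi]=\frac1{Z_E^2}\sum_{\partial n_1=B,\ \partial n_2=\emptyset}\frac{J^{n_1}}{n_1!}\,\frac{J^{n_2}}{n_2!}\,\Phi(n_1,n_2),
\qquad \nu_{au}(A)=M_{au}[\cl(a)=A].
\]
Note that $\nu_{au}=\nu_{ua}$. The switching lemma gives
\begin{equation}\label{sw}
M_{xy}[x\lr z]=G_E(x,z)G_E(z,y),\qquad
M_{xyuw}[x\nlr y]=\langle\sigma_x\sigma_y;\sigma_u\sigma_w\rangle .
\end{equation}
In particular $M_\emptyset[x\lr z]=G_E(x,z)^2$. On the torus with its ghost, it also gives $\sum_uM_{0u}[0\nlr g]=\chi$.

No current leaves a union of clusters. So when such a union is fixed, the sums over the currents inside and outside it separate. We call this {\em factorisation}. Let $P_{F,F'}$ be the law of two independent sourceless currents, one on $F$ and one on $F'$. Factorisation gives
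\begin{equation}\label{fact}
P_{F,F'}(\cl(b)=A)=W(A)\,\frac{Z_{F\setminus A}}{Z_F}\,\frac{Z_{F'\setminus A}}{Z_{F'}} ,
\end{equation}
where $W(A)$ depends only on those edges of $F$ and $F'$ that have both endpoints in $A$.

\bigskip
The estimate (\ref{arm}) is used through three consequences. For every set $D$ of sites and every $r\ge1$,
\begin{gather}
G_D(x,y)\lesssim(1+|x-y|)^{-2\rho},\label{two}\\
P_{D,D}\big(\cl(z)\mbox{ contains a site at distance}\ge r\mbox{ from }z\big)\lesssim r^{-2\rho}.\label{reach}
\end{gather}
Also, once $N$ is large in terms of $h$,
\begin{equation}\label{mag}
m\lesssim h^{\rho/(3-\rho)} .
\end{equation}

For (\ref{two}), following Tasaki \cite{ta}, restore the missing sites, raise $\beta$ to $\beta_c$, and fix to $+1$ all spins outside the boxes of radius $R=\lfloor|x-y|/2\rfloor-1$ about $x$ and $y$. This can only increase the correlation, and it gives $\pi(R)^2$. The case $|x-y|\le1$ is trivial.

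For (\ref{reach}) we may suppose that $r\le N/2$. Let $\Lambda$ be the box of radius $R=\lfloor r/2\rfloor$ about $z$, and identify all sites of $D\setminus\Lambda$ to one vertex $g'$. For $A\subset\Lambda$, this amounts to adding infinite couplings that do not touch $A$. It leaves $W(A)$ unchanged, and by (\ref{ratio}) it does not increase $Z_{D\setminus A}/Z_D$. Summing (\ref{fact}) over $A\subset\Lambda$, we see that $P_{D,D}(\cl(z)\subset\Lambda)$ is at least the probability of $z\nlr g'$ in the new graph. By (\ref{sw}) and Griffiths' inequalities, that probability is at least $1-\pi(R)^2$.

For (\ref{mag}), fix to $+1$ the spins outside $\Lambda_R$. By GHS, non-negative fields reduce truncated correlations. Hence
\[
m\le\pi(R)+h\sum_{x\in\Lambda_R}G_{\Lambda_R}(0,x)\lesssim R^{-\rho}+hR^{3-2\rho},
\]
and we take $R=\lceil h^{-1/(3-\rho)}\rceil$.

\bigskip
We also need Aizenman's backbone \cite{ai}. Order the edges at each vertex, and let $n$ have sources $ay$. Start at $a$. At the current vertex, examine in order the edges not yet examined, until one with $n_e$ odd is found, and cross it. Stop on first arrival at $y$. By parity, the walk cannot get stuck earlier.

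A walk $\omega$ from $a$ is {\em admissible} if it can be an initial segment of this procedure. It then determines the set $\bar\omega$ of edges examined so far, each of which has an endpoint on $\omega$. Put
\[
F_\omega=E\setminus\bar\omega,\qquad
\lambda(\omega)=\frac{Z_{F_\omega}}{Z_E}\prod_{e\in\omega}\sinh J_e\prod_{e\in\bar\omega\setminus\omega}\cosh J_e .
\]
Suppose that $\omega$ ends at $w$ and does not visit $y$ before its end. The backbone begins with $\omega$ exactly when $n$ is odd on $\omega$ and even on the rest of $\bar\omega$. The current on $F_\omega$ then has sources $wy$. So these currents have total weight
\begin{equation}\label{prefix}
Z_E\,\lambda(\omega)\,G_{F_\omega}(w,y).
\end{equation}

Now suppose that $\omega$ ends on first arrival at a site $u$, and that $e$ is an edge from $u$ to a vertex not on $\omega$. Then $e$ has not been examined, so the walk $\omega'$ formed by appending $e$ is admissible. The set $F_\omega\setminus F_{\omega'}$ consists of edges at $u$, and (\ref{ratio}) gives
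\begin{equation}\label{ext}
\lambda(\omega)\le e^{\kappa}\lambda(\omega')/\sinh J_e .
\end{equation}

\bigskip
We come to the central inequality. Let $a$ be a site and $U$ a set of sites. Let $b$ be the ghost if the graph has one, and any site otherwise. Define
\begin{equation}\label{K}
K(a,b;U)=\sum_{(u,w):\,w\in U}M_{au}[a\nlr b,\ w\lr b]
=\sum_{(u,w):\,w\in U}\ \sum_A\nu_{au}(A)\,G_{E\setminus A}(w,b)^2 .
\end{equation}
The two forms agree by factorisation and (\ref{sw}). Let $\Omega_w$ be the set of admissible walks from $a$ that end on first arrival at $w$ and do not visit $b$ before their end. We claim that
\begin{equation}\label{key}
K(a,b;U)^2\lesssim G_E(a,b)\;P_{E,E}(b\lr U)\sum_{w\in U}G_E(w,b)\sum_{\omega\in\Omega_w}\lambda(\omega).
\end{equation}

To prove this we may take $a\ne b$, since otherwise $K=0$. Fix $(u,w)$, and consider a pair of currents that contributes to $M_{au}[a\nlr b,\ w\lr b]$. The backbone $\omega$ of $n_1$ lies in $\cl(a)$, so it visits neither $w$ nor $b$. The cluster $\cl(b)$ contains $w$ and no vertex of $\omega$. It is therefore unchanged if $n_1$ is erased on $\bar\omega$. What remains of $n_1$ is a sourceless current on $F_\omega$. Thus
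\begin{equation}\label{step1}
M_{au}[a\nlr b,\ w\lr b]\le\sum_\omega\lambda(\omega)\sum_AP_{F_\omega,E}(\cl(b)=A).
\end{equation}
Here $\omega$ runs over the walks in $\Omega_u$ that avoid $w$ and $b$, and $A$ over the sets that contain $w$ and no vertex of $\omega$.

Append the bond $uw$ to $\omega$, giving $\omega'\in\Omega_w$. Every edge of $\bar\omega'$ has an endpoint on $\omega$, so none lies inside $A$. The factor $W(A)$ in (\ref{fact}) is therefore the same for every pair of edge sets chosen from $E$, $F_\omega$ and $F_{\omega'}$. By (\ref{ratio}) and (\ref{fact}),
\[
P_{F_\omega,E}(\cl(b)=A)\le e^\kappa\, W(A)\frac{Z_{F_{\omega'}\setminus A}}{Z_{F_{\omega'}}}\frac{Z_{E\setminus A}}{Z_E}
=e^\kappa\sqrt{P_{F_{\omega'},F_{\omega'}}(\cl(b)=A)\,P_{E,E}(\cl(b)=A)} .
\]
The point of this step is that the law $P_{E,E}$ does not depend on the backbone. Put
\[
\mu(\omega')=G_{F_{\omega'}}(w,b),\qquad
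p(\omega')=P_{E,E}\big(\mbox{$w$ is the first vertex of $\omega'$ in $\cl(b)$}\big).
\]
By the Cauchy--Schwarz inequality and (\ref{sw}), the sum over $A$ in (\ref{step1}) is at most $e^\kappa\mu(\omega')\sqrt{p(\omega')}$.

The walk $\omega'$ determines $\omega$, $u$ and $w$. So (\ref{ext}) and a second use of Cauchy--Schwarz give
\[
K(a,b;U)^2\lesssim\Big(\sum_{\omega'}\lambda\mu\sqrt p\Big)^2\le\Big(\sum_{\omega'}\lambda\mu\Big)\Big(\sum_{\omega'}\lambda\mu p\Big),
\]
where $\omega'$ runs over the union of the sets $\Omega_w$, $w\in U$. In the first factor we use $\mu(\omega')\le G_E(w,b)$.

For the second factor, (\ref{prefix}) shows that $Z_E\lambda(\omega')\mu(\omega')$ is the weight of the currents with sources $ab$ whose backbone begins with $\omega'$. For any one backbone, the events defining $p(\omega')$ for its different initial segments are disjoint. Each of them implies $b\lr U$. The second factor is therefore at most $G_E(a,b)P_{E,E}(b\lr U)$, and (\ref{key}) follows.

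\bigskip
We first apply (\ref{key}) to the torus with its ghost, and write $K_h=K(0,g;\T)$. Appending the edge $wg$ to a walk in $\Omega_w$ gives a walk in $\Omega_g$, and different walks have different extensions. By (\ref{prefix}), the weights $\lambda$ of the walks in $\Omega_g$ add up to $m$. So (\ref{ext}) gives $\sum_{w\in\T}\sum_{\omega\in\Omega_w}\lambda(\omega)\lesssim m/h$, and hence
\begin{equation}\label{Kh}
K_h\lesssim m^{3/2}h^{-1/2}.
\end{equation}

This controls the response of the energy to the field. By (\ref{sw}), $\partial m/\partial\beta$ is the sum over bonds $uw$ of $M_{0guw}[0\nlr g]$. A cluster contains an even number of sources, so on this event $\cl(0)$ contains exactly one of $u$ and $w$. By factorisation and Cauchy--Schwarz,
\[
\frac{\partial m}{\partial\beta}=\sum_{(u,w)}\sum_{A\not\ni g}\nu_{0u}(A)\,G_{E\setminus A}(w,g)\le\sqrt{6\chi K_h}.
\]
Since $\partial m/\partial\beta=3\,\partial\varepsilon/\partial h$ and $\chi\le m/h$, we obtain
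\begin{equation}\label{dh}
\frac{\partial\varepsilon}{\partial h}\lesssim m^{5/4}h^{-3/4}.
\end{equation}

\bigskip
Next we treat the specific heat in a field. The same parity argument, applied to (\ref{sw}), gives
\begin{equation}\label{C}
\frac{\partial\varepsilon}{\partial\beta}=\frac1{6|\T|}\sum_{(x,y)}\sum_{(u,w)}M_{xyuw}[x\lr u,\ y\lr w,\ x\nlr y].
\end{equation}
At most one of the clusters $\cl(x)$ and $\cl(y)$ contains the ghost. By factorisation and (\ref{sw}), the part of the summand with $g\in\cl(y)$ is
\[
\sum_A\nu_{xu}(A)G_{E\setminus A}(y,g)G_{E\setminus A}(w,g)\le\frac12\sum_A\nu_{xu}(A)\big[G_{E\setminus A}(y,g)^2+G_{E\setminus A}(w,g)^2\big].
\]
Since $\nu_{xu}=\nu_{ux}$, this part contributes at most $K_h$ to (\ref{C}). By symmetry, so does the part with $g\in\cl(x)$. Hence
\[
\partial\varepsilon/\partial\beta\le2K_h+\Theta,
\]
where $\Theta$ is the part of (\ref{C}) in which neither cluster contains $g$.

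To bound $\Theta$ we compare the sizes $k=|\cl(x)|$ and $l=|\cl(y)|$. By symmetry we may impose $k\le l$, at the cost of a factor 2. In that case
\begin{equation}\label{size}
1\le\frac52\,l\int_0^1e^{-q(k+l)}\,dq ,
\end{equation}
because $l\int_0^1e^{-2ql}\,dq\ge(1-e^{-2})/2>2/5$. We insert (\ref{size}), drop the condition $k\le l$, and write $l$ as the number of sites $z$ with $z\lr y$.

Now mark each site independently with probability $1-e^{-q}$. The factor $e^{-q(k+l)}$ is the probability that neither cluster is marked. Let $D$ be the set of sites whose cluster contains neither a mark nor the ghost. Let $\mathbb E_q$ denote the average over $D$ when both currents are sourceless. This law is translation invariant.

Factorising over the complement of $D$ turns the weight of two unmarked, ghost-free clusters into the $\mathbb E_q$-average of their weight in the graph $D$. Factorising again over $\cl(x)$, and using (\ref{sw}), we find
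\[
\Theta\le\frac5{6|\T|}\int_0^1dq\;\mathbb E_q\sum_{(x,y)}\sum_{(u,w)}\sum_z\sum_A\nu^D_{xu}(A)\,G_{D\setminus A}(y,z)\,G_{D\setminus A}(z,w).
\]
Here all sites lie in $D$, and $\nu^D$ is computed in the graph $D$. As before, we bound the product by the mean of the two squares. Writing $K_D$ for (\ref{K}) in the graph $D$, we get
\begin{equation}\label{theta}
\Theta\le5\int_0^1dq\;\frac1{|\T|}\,\mathbb E_q\sum_{a,z\in D}K_D(a,z;D).
\end{equation}

Let $\chi_D(x)=\sum_zG_D(x,z)$, which is zero if $x\notin D$ and at least 1 otherwise. Put
\[
X(q)=\mathbb E_q\,\chi_D(0),\qquad Y(q)=\mathbb E_q\,\chi_D(0)^2\ge X(q).
\]
For $r=1,2,4,\dots$, let $U_r(z)=\{w\in D:\ r\le1+|w-z|<2r\}$. By (\ref{prefix}), $\sum_{\omega\in\Omega_w}\lambda(\omega)\le G_D(a,w)$. So (\ref{key}) and (\ref{reach}) give
\[
K_D(a,z;U_r(z))^2\lesssim r^{-2\rho}\,G_D(a,z)\sum_{w\in U_r(z)}G_D(a,w)\,G_D(w,z).
\]
For fixed $w$, the sum of $G_D(w,z)$ over the relevant $z$ is at most $\chi_D(w)$. By (\ref{two}) it is also $\lesssim r^{3-2\rho}$. Cauchy--Schwarz over $a$, $z$ and $D$, with translation invariance, now gives
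\[
\frac1{|\T|}\,\mathbb E_q\sum_{a,z\in D}K_D(a,z;U_r(z))\lesssim r^{-\rho}X^{1/2}\min\big(r^{3-2\rho}X,\,Y\big)^{1/2}.
\]
Since $0<\rho<3/4$, the right side grows geometrically until $r^{3-2\rho}=Y/X$, and decays geometrically afterwards. Its sum over $r$ is therefore $\lesssim X(Y/X)^s$, with $s$ as in (\ref{point}). Thus (\ref{theta}) becomes
\begin{equation}\label{XY}
\Theta\lesssim\int_0^1X(q)^{1-s}\,Y(q)^s\,dq .
\end{equation}

The functions $X$ and $Y$ are related. By factorisation,
\[
X(q)=\sum_zM_{0z}\big[e^{-q|\cl(0)|}\,{\bf1}(0\nlr g)\big],
\]
so $X(0)=\chi$. Differentiating brings down the number of sites $z'$ in $\cl(0)$. By (\ref{sw}) and translation invariance,
\[
-X'(q)=\mathbb E_q\sum_{z'}G_D(0,z')\,\chi_D(z')=Y(q)\ge X(q)^2 .
\]
It follows that $X$ decreases, that $X(q)\le\min(\chi,1/q)$, and that the integral of $Y$ over $[q,2q]$ is at most $X(q)$. By H\"older's inequality, the interval $[q,2q]$ contributes to (\ref{XY}) at most
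\[
\big(qX(q)\big)^{1-s}X(q)^s\le q^{1-s}\min(\chi,1/q).
\]
As $0<s<1$, summing over $q=\frac12,\frac14,\dots$ gives $\Theta\lesssim\chi^s$. Together with (\ref{Kh}), this proves
\begin{equation}\label{db}
\frac{\partial\varepsilon}{\partial\beta}\lesssim(m/h)^s+m^{3/2}h^{-1/2}.
\end{equation}

\bigskip
It remains to integrate (\ref{dh}) and (\ref{db}). For $h>0$ the torus averages converge, as $N\to\infty$, to their values in the unique infinite-volume state. As $h\downarrow0$ these tend to the zero-field values, because $\pi(R)\to0$.

Put $L=h^{-1/(3-\rho)}$, so that (\ref{mag}) reads $m\lesssim L^{-\rho}$. For large $N$ the two differential inequalities become
\[
h\,\frac{\partial\varepsilon}{\partial h}\lesssim L^{-\rho-3/4},\qquad
\frac{\partial\varepsilon}{\partial\beta}\lesssim L^{3/2-2\rho},
\]
uniformly in $\beta_c/2\le\beta\le\beta_c$. Integrate the first over fields in $[h_1,h]$, and the second from $\beta$ to $\beta_c$. Then let $N\to\infty$ and $h_1\downarrow0$. By Griffiths' inequalities $\varepsilon(\beta)\le\varepsilon(\beta_c)\le\varepsilon(\beta_c,h)$, so
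\[
\varepsilon(\beta_c)-\varepsilon(\beta)\le[\varepsilon(\beta_c,h)-\varepsilon(\beta,h)]+[\varepsilon(\beta,h)-\varepsilon(\beta)]\lesssim tL^{3/2-2\rho}+L^{-\rho-3/4}.
\]
The choice $L^{9/4-\rho}=1/t$ gives (\ref{main}).

For (\ref{point}), recall that when $\beta<\beta_c$ correlations decay exponentially \cite{abf}, so $\chi(\beta)$ is finite and $C(\beta)$ exists. Integrate (\ref{db}) from $\beta'$ to $\beta$, and let $N\to\infty$. By GHS and Griffiths' inequalities, $m\le h\chi(\beta)$ throughout this range. Letting $h\downarrow0$ removes the second term of (\ref{db}) and leaves
\[
\varepsilon(\beta)-\varepsilon(\beta')\lesssim(\beta-\beta')\,\chi(\beta)^s .
\]
Letting $\beta'\uparrow\beta$ completes the proof.

\bigskip
The endpoint $\rho=1/2$ is also available. Proposition 1.3 of \cite{lmx} shows that $\pi(R)^2$ is comparable to the critical two-point function at distance $R$. It uses a bubble bound, quoted there as proved by Huang and by Chang, Liu, Ma and Xu. The infrared bound \cite{fss} then gives (\ref{arm}) with $\rho=1/2$. With this input, (\ref{main}) and (\ref{point}) hold with the exact powers $5/7$ and $1/4$. The inequalities $\alpha\le2/7$ and $\alpha\le\gamma/4$ do not need it.

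We have added no series coefficients and have not sharpened the numerical value of $\alpha$. Nor do we prove that $\alpha$ exists or is positive. What is improved is the range that can be excluded by proof. The bound $2/7=0.2857\ldots$ also lies below the certified bootstrap bound of Reehorst \cite{re}. He obtains $\nu>100/177$, which corresponds to $\alpha<0.306$, assuming a conformal scaling limit with prescribed gaps in its spectrum. Table \ref{t1} sets the bounds beside the estimates.

\begin{table}[h]
\centering
\begin{tabular}{||l|l|l||}
\hline
$\alpha$ & Method & Reference\\
\hline
$\le2/7$ & Proof & This work\\
$\le1/2$ & Proof & From \cite{lmx,leb,ghs}\\
$\le1$ & Proof & \cite{so,ag}\\
$<0.306$ & Certified bootstrap, conditional & \cite{re}\\
$0.101(4)$ & Series & \cite{ge}\\
$0.104(1)$ or $0.108(1)$ & Series, for two values of $\beta_c$ & \cite{af}\\
$0.110087$ & Bootstrap & \cite{ch}\\
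\hline
\end{tabular}
\caption{Bounds on $\alpha$ and estimates of $\alpha$}
\label{t1}
\end{table}

\section*{Acknowledgements}
Several of the ideas used here come from earlier work. Summing first-hitting probabilities along a path to bound an escape probability is Lawler's device for loop-erased walks \cite{la}. The quantity $K_h$ is an average of the boundary sum of Duminil-Copin and Tassion \cite{dt}. The square-root bound (\ref{Kh}) is analogous to that of Aizenman, Kesten and Newman \cite{akn} for percolation, and the marks play the part of the ghost field of that theory.

\end{document}
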